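\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\Si{\Sigma}
\def\si{\sigma}
\def\om{\omega}
\def\eps{\varepsilon}
\def\D{\partial}
\def\tits{\partial_{T}}
\def\geo{\partial_{\infty}}
\def\acts{\curvearrowright}
\def\<{\langle}
\def\>{\rangle}
\def\cG{\mathcal G}
\def\cZ{\mathcal Z}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Vor}{Vor}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
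\newtheorem{dfn}[thm]{Definition}

\begin{document}

\title[Rank rigidity and periodic Morse flats]{Rank rigidity for CAT(0) spaces with a periodic Morse flat}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Ballmann's Rank Rigidity Conjecture for every locally compact, geodesically complete CAT(0) space with a geometric group action which contains a periodic Morse flat: either the group contains a rank one isometry, or the space is a symmetric space, a Euclidean building or a product. Nothing is assumed about the dimension of the space, the rank of its other geodesics, or the recurrence of its geodesic flow. The duality condition is established on the way. For irreducible spaces our hypothesis is also necessary, so the conjecture is equivalent to the existence of one periodic Morse flat.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

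\subsection{Main results}

A discrete cocompact group of isometries of a CAT(0) space is expected to detect some negative curvature, unless the space belongs to a short list of models. An axial isometry has \emph{rank one} if its axis does not bound a flat half-plane, and the expectation is the following \cite{Bal95,BaBu}.

\begin{conj}[Rank Rigidity]
Let $X$ be a locally compact, geodesically complete CAT(0) space with a geometric group action $\Ga\acts X$. Then $\Ga$ contains a rank one isometry, or $X$ is a Riemannian symmetric space or a Euclidean building of rank at least $2$, or $X$ is a non-trivial metric product.
\end{conj}

The conjecture has two halves. The \emph{Closing Lemma} asks for a rank one isometry when the Tits boundary has diameter larger than $\pi$. \emph{Diameter Rigidity} asks for one of the models when the diameter is $\pi$. The second half contains \emph{Higher Rank Rigidity}, where each geodesic is assumed to lie in a $2$-flat.

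Rank Rigidity is known for Hadamard manifolds \cite{Bal85,BS,EH}, for $2$-dimensional polyhedra and $3$-dimensional Euclidean polyhedra \cite{BB95,BB00}, and for cube complexes \cite{CS}. Following work of Ricks \cite{Ricks}, Stadler proved it for spaces without $3$-flats \cite{St3}.

Without a cell structure or a bound on the dimension, the closest results are two theorems of Stadler. A flat is \emph{$G$-periodic} if a subgroup of $G$ acts geometrically on it, and \emph{periodic} if this holds for $G=\Isom(X)$. A periodic $n$-flat, $n\geq1$, is \emph{Morse} if it does not bound a flat $(n+1)$-half-space.

\begin{thm}[{\cite[Main Theorem]{St2}}]\label{thm_st2}
Let $X$ be a locally compact CAT(0) space with a geometric group action and a periodic Morse $n$-flat, $n\geq 2$. If every geodesic of $X$ lies in an $n$-flat, then $X$ is a symmetric space, a Euclidean building or a non-trivial product.
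\end{thm}

A group $G$ of isometries satisfies the \emph{duality condition} if for every complete geodesic $c$ there are $g_j\in G$ with $g_j^{\pm1}c(0)\to c(\pm\infty)$. This says that the geodesic flow is nonwandering modulo $G$. Ballmann asked whether it holds for all geometric actions on geodesically complete spaces \cite[Question~III.1.6]{Bal95}.

\begin{thm}[{\cite[Theorem~C]{St4}}]\label{thm_st4}
Let $X$ be a cocompact, locally compact, geodesically complete CAT(0) space whose Tits boundary has a non-empty relatively compact open subset. If a group $G$ of isometries satisfies the duality condition, then $G$ contains a rank one isometry, or $X$ is a symmetric space, a Euclidean building or a non-trivial product.
\end{thm}

A periodic Morse flat provides the open subset required here \cite{St1}. So both theorems combine one such flat with a hypothesis on \emph{all} geodesics: maximal rank in the first, recurrence in the second. We show that neither hypothesis is needed.

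\begin{mainthm}
Let $X$ be a locally compact, geodesically complete CAT(0) space with a geometric group action $\Ga\acts X$. Suppose that $X$ contains a periodic Morse flat. Then $\Ga$ contains a rank one isometry, or $X$ is a Riemannian symmetric space or a Euclidean building of rank at least $2$, or $X$ is a non-trivial metric product.
\end{mainthm}

Thus the Closing Lemma, Diameter Rigidity and Higher Rank Rigidity all hold for these spaces. The Main Theorem follows from Theorem~\ref{thm_st4} and the next result, which answers Ballmann's question in the same generality. Its proof occupies most of the paper.

\begin{introthm}\label{thm_A}
Let $\Ga\acts X$ be a geometric action on a locally compact, geodesically complete CAT(0) space, and let $\Ga\leq G\leq\Isom(X)$. If $X$ contains a $G$-periodic Morse flat, then every orbit closure of $G$ in $\geo X$ is minimal, and $G$ satisfies the duality condition.
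\end{introthm}

In the corollaries, $\Ga\acts X$ is as in Theorem~\ref{thm_A}. The existence of a $\Ga$-periodic Morse flat depends only on the abstract group $\Ga$; in \cite{St4} such groups are said to have \emph{finite Morse rank}.

\begin{introcor}\label{cor_B}
If $\Ga$ has finite Morse rank, then $X$ is a product of a Euclidean space, rank one spaces, and irreducible symmetric spaces and Euclidean buildings of higher rank. This applies whenever $\Ga$ contains $\Z^n$ and $X$ contains no $(n+1)$-flat.
\end{introcor}

So Rank Rigidity holds for every action in which some flat of maximal dimension is periodic.

\begin{introcor}\label{cor_C}
If $X$ is irreducible and not a point, then Rank Rigidity holds for $\Ga\acts X$ if and only if $X$ contains a periodic Morse flat.
\end{introcor}

We do not prove that periodic Morse flats always exist, so the conjecture in full generality is not settled here. By Corollary~\ref{cor_C}, that existence is exactly what remains.

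\subsection{Strategy}

Let $S$ be the ideal boundary of the periodic Morse flat. Every ideal point lies in the orbit closure of a point of $S$, so we have to show that points of $S$ have minimal orbit closures. We use the enveloping semigroup of the boundary action, as introduced in this context by Guralnik and Swenson \cite{GS}. It yields incompressible convex subsets of $S$, which we call \emph{chambers}. Their points have minimal orbit closures, and our task is to prove that they cover $S$. A priori a chamber might be a single point.

The centers of the chambers form a minimal set $M$. Consider a complete geodesic from an ideal point $\ell$ to a point of $M$. It bounds a flat half-plane in each direction in which the largest distance to $M$ falls off from $\ell$ at unit speed. We call these directions \emph{horizontal}, after their counterparts for the submetries of \cite{Lyt,St2}. Distances to minimal sets were used before in \cite{BaBu,PS,Ricks}.

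In the absence of recurrence, a geodesic could gain horizontal directions as it runs towards $M$. The heart of the proof is to exclude this. We measure the horizontal directions by packing numbers and choose a geodesic for which these are maximal. Its backward endpoint is visible from an open subset of $M$. By minimality, its horizontal directions can then be transplanted to every other geodesic ending in $M$, which leaves no room for a gain. This is a version of the fact that an isometric embedding of a compact metric space into itself is onto.

It follows that the Voronoi cell of a point of $M\cap S$ lies in the sphere spanned by its chamber. If the cell is larger than the chamber, then we find a third hemisphere attached to $S$ along a wall of the chamber. A connectedness argument puts all of $M\cap S$ on one side of this wall, and that is impossible.

\subsection{Organization}

Section~\ref{sec_pre} collects background and proves a lemma on flat sectors asymptotic to a periodic flat. Section~\ref{sec_ch} constructs the chambers and shows that generic points of $M$ are Tits-isolated in $M$. Section~\ref{sec_hor} contains the packing argument. In Section~\ref{sec_final} we cover $S$ by chambers and deduce the results above.

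\section{Preliminaries}\label{sec_pre}

General references are \cite{Bal95,BH,Leeb}. Throughout, $X$, $\Ga$ and $G$ are as in Theorem~\ref{thm_A}. We fix a base point $o\in X$ and a non-principal ultrafilter $\om$ on $\N$.

\subsection{CAT(0) spaces}

We write $|\cdot,\cdot|$ for the distance in $X$ and also for the Tits angle on $\geo X$. Thus ideal points have distance at most $\pi$, with equality for \emph{antipodes}. The resulting space $\tits X$ is CAT(1) and finite-dimensional \cite{Kle}. Convergence of ideal points refers to the cone topology. The Tits angle is lower semicontinuous, and $\angle_x(\xi,\eta)$ is upper semicontinuous.

The Busemann function $b_\xi$ is normalized at $o$. Along a ray to $\eta$, its slope increases to $-\cos|\xi,\eta|$. In any complete CAT(0) space:
\begin{equation}\label{eq_proj}
\text{projection to a closed convex set $Y$ with $\xi\in\geo Y$ does not increase $b_\xi$.}
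\end{equation}

By the Lune Lemma, the geodesics of length $\pi$ between two antipodes in a CAT(1) space form a spherical suspension. Likewise, two round hemispheres with common boundary either form a round sphere or bound a spherical lune \cite[Lemma~2.5]{BB99}, \cite[Lemma~4.1]{Lyt}. A round sphere in $\tits X$ bounds a flat or a round hemisphere \cite[Proposition~2.1]{Leeb}.

A \emph{line} is a complete geodesic $c$, and its endpoints are $c^\pm$. Its parallel set splits as $P(c)=\R\times Y_c$. Every Tits geodesic of length $\pi$ from $c^-$ to $c^+$ is the ideal boundary of a flat half-plane bounded by $c$, and $\tits P(c)$ is the suspension of $\tits Y_c$. So each point of $\tits P(c)\setminus\{c^\pm\}$ has a \emph{direction} in $\geo Y_c$.

For $\ell\in\geo X$, let $X_\ell$ be the complete CAT(0) space of strong asymptote classes at $\ell$ \cite[Section~2.1.3]{Leeb}. The cross sections $Y_c$ of all lines with $c^-=\ell$ embed in $X_\ell$ as closed convex sets. The direction in $\geo X_\ell$ of a point lying in several $\tits P(c)$ does not depend on $c$.

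\begin{lem}\label{lem_invisible}
Let $\xi,\eta$ be antipodes which are not joined by a line, and let $Z=\{\zeta:|\xi,\zeta|+|\zeta,\eta|=\pi\}$. Then some $z\in Z$ is within distance $\frac\pi2$ of all points of $Z$.
\end{lem}

\begin{proof}
At a minimum of $b_\xi+b_\eta$ the rays to $\xi$ and $\eta$ would form a line, so there is no minimum. The non-empty sublevel sets have ideal boundary $Z$. The projections of $o$ to them subconverge to a point $z\in Z$ as the level decreases. By \eqref{eq_proj}, $b_\zeta\leq0$ on the ray $oz$ for all $\zeta\in Z$.
\end{proof}

\subsection{Dynamics at infinity}

Let $E$ be the closure of $G$ in the space of self-maps of $\geo X$ with the topology of pointwise convergence. It is a compact semigroup of $1$-Lipschitz maps of $\tits X$, and $E\xi$ is the closure of $G\xi$ \cite{GS}.

Given a ray $\gamma$ to $\xi$, choose $t_j\to\infty$ and $g_j\in G$ such that $g_j\gamma(t_j)$ is bounded. We say that $T=\lim_\om g_j\in E$ \emph{pulls from} $\xi$. The rays $g_j\gamma(t_j+\cdot)$ converge along $\om$ to a line $c$ with $c^+=T\xi$. The map $T$ preserves distances from $\xi$ and takes values in $\tits P(c)$. If $c'$ is a line to $\xi$, then the restriction of $T$ to $\tits P(c')$ is induced by an isometric embedding $P(c')\to P(c)$.

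Points $\xi,\eta$ are \emph{dual} if $g_j^{-1}o\to\xi$ and $g_jo\to\eta$ for some $g_j\in G$. The set of points dual to $\xi$ is non-empty, closed and invariant. We use $\pi$-convergence \cite[Lemma~19]{PS}, \cite[Section~2]{St2} in the following form. If $\xi$ and $\eta$ are dual, then
\begin{equation}\label{eq_pi}
\text{for every $\zeta\in\geo X$ there is $\zeta'\in E\zeta$ with }\ |\xi,\zeta|+|\zeta',\eta|\leq\pi .
\end{equation}
In particular, if $\zeta$ is an antipode of $\xi$, then $E\zeta$ contains all points dual to $\xi$. Hence:
\begin{equation}\label{eq_dual}
\text{if $E\zeta$ is minimal, then $\zeta$ is dual to each of its antipodes.}
\end{equation}

Write $X=\R^{j_0}\times X'$, where $X'$ has no Euclidean factor, and put $S_0=\geo\R^{j_0}$. The group $G$ preserves this splitting. Since it contains $\Ga$, it fixes no point of $\geo X'$ \cite[Proposition~3.15]{CM2}. Theorem~\ref{thm_A} is clear for flat $X$, so we assume that $X'$ is not a point.

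\subsection{Periodic Morse flats}

Let $F\cong\R^n$ be a $G$-periodic Morse flat with origin $o$. We identify $S=\tits F$ with the unit sphere of $\R^n$. By Bieberbach's theorem, some subgroup $\La\leq G$ acts on $F$ cocompactly by translations.

\begin{thm}[{\cite[Theorem~D]{St1}}]\label{thm_reg}
There is a finite union $\Si\subset S$ of proper round subspheres such that $S\setminus\Si$ is open in $\tits X$.
\end{thm}

We call these subspheres \emph{singular} and the points of $S\setminus\Si$ \emph{regular}. A Tits geodesic cannot leave $S$ at a regular point.

For $s\in S$, let $P(s)$ be the parallel set of the line $\R s\subset F$. Choose $T_s\in E$ which pulls from $s$ along elements of $\La$. It fixes $S$ pointwise and takes values in $\tits P(s)$. The same elements show that $s$ and $-s$ are dual.

If $s$ is regular, then $\tits P(s)=S$. So $E$ contains a $1$-Lipschitz retraction $\rho:\tits X\to S$, as in \cite[Section~2]{St2}. In particular, every $\xi\in\tits X$ has an antipode in $S$, namely $-\rho\xi$.

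The limit argument in the next proof is modelled on \cite[Lemma~2.3.1]{HK}.

\begin{lem}\label{lem_overlap}
Let $H\subset X$ be a flat sector whose ideal boundary is a non-trivial arc starting at $s\in S$. If $T_s(\geo H)\subset S$, then a non-trivial initial segment of $\geo H$ lies in $S$.
\end{lem}

\begin{proof}
Use Euclidean coordinates $(t,l)$ on $H$, with $l\geq 0$, such that the rays $t\mapsto(t,l)$ are asymptotic to $s$. The elements of $\La$ defining $T_s$ take $H$, in the limit, to a flat half-plane in $P(s)$. Its ideal boundary starts in $S$ and hence lies in $S$. So this half-plane is within some distance $D$ of $F$, and
\begin{equation}\label{eq_D}
\lim_{t\to\infty}|(t,l),F|\leq D\qquad\text{for all } l\geq0 .
\end{equation}

Suppose that $\geo H\cap S=\{s\}$. Let $\Omega\subset H$ be the convex set of points within distance $D'=D+2+|(0,0),F|$ of $F$. Then $\geo\Omega=\{s\}$. So for large $t$ there are points $p_t=(t,l(t))$ with $|p_t,F|=D'$ and $l(t)/t\to0$.

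The segment from $(0,0)$ to $p_t$ and the ray $p_ts$ lie in $\Omega$, and the angle between them tends to $\pi$. Move $p_t$ into a compact set by $\La$ and pass to a limit. We obtain a line to $s$ at constant distance $D'$ from $F$, and such a line lies in $P(s)$. Since $\La$ preserves $P(s)$, some $p_t$ is within distance $1$ of a line in $P(s)$ at distance $D'$ from $F$. Then the ray $p_ts$ stays at distance at least $D'-1$ from $F$, contrary to \eqref{eq_D}.
\end{proof}

\section{Chambers}\label{sec_ch}

\subsection{Incompressible sets}

The restrictions $T|_S$ of those $T\in E$ with $T(S)\subset S$ form a semigroup of $1$-Lipschitz maps, which is compact in the uniform topology. Choose an idempotent in its minimal ideal \cite{HM}, and compose it with $\rho$. We obtain a retraction
\[u:\tits X\to C\subset S,\qquad u\in E,\]
such that $\Theta=\{uT|_C:T\in E\}$ is a group. The set $C$ is compact and convex, so $\Theta$ consists of isometries. Therefore every $T\in E$ is isometric on $C$; in the language of \cite{GS}, $C$ is incompressible. Moreover, $Ea$ is minimal for every $a\in C$, because $\Theta$ is a group.

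\begin{dfn}
A \emph{chamber} is a map $\iota=T|_C$ with $T\in E$, or its image. It is \emph{normalized} if $u\iota=\id$.
\end{dfn}

Every chamber can be normalized by precomposing with an element of $\Theta$. Let $A\subset\R^n$ be the linear span of $C$. The interior of $C$ and its boundary $\D C$ are taken in the sphere $S\cap A$. A chamber in $S$ extends to a linear isometric embedding $\iota:A\to\R^n$. By compactness of $E$, the chambers in $S$ form a compact family.

\begin{lem}\label{lem_chamber}
Let $\iota$ be a chamber.
\begin{enumerate}
\item[(i)] If $a,b\in C$, then $\iota b\in\tits P(c)$ for every line $c$ to $\iota a$. In particular, $\angle_x(\iota a,\iota b)=|a,b|$ for all $x\in X$.
\item[(ii)] Suppose that $\iota(C)\subset S$, that $a$ is an interior point of $C$, and that $\zeta\in S$ satisfies $\angle_x(\iota a,\zeta)=|\iota a,\zeta|$ for all $x\in X$. Then $\zeta\in\iota(C)$.
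\end{enumerate}
\end{lem}

\begin{proof}
(i) The slope of $b_{\iota b}$ along $c$ increases from some value $-\cos\varphi$ to $-\cos|a,b|$. If $T$ pulls from $c^-$ along $c$, then $|T\iota a,T\iota b|=\varphi$. Since $T\iota$ is isometric, $\varphi=|a,b|$, and the slope is constant. By geodesic completeness, every $x$ lies on such a line.

(ii) We may assume that $\iota$ is normalized. Upper semicontinuity of angles gives $|a,u\zeta|=|\iota a,\zeta|$. Thus the linear function $v\mapsto\<u\zeta,v\>-\<\zeta,\iota v\>$ on $A$ vanishes at $a$. It is non-negative on $C$ because $u$ is $1$-Lipschitz, so it vanishes identically. Taking $v=u\zeta$ gives $\zeta=\iota u\zeta$.
\end{proof}

\subsection{The set of centers}

The semigroup $E$ respects the join $\tits X=S_0\circ\tits X'$ and acts isometrically on $S_0$. So $C=S_0\circ C'$ with $\emptyset\neq C'\subset\tits X'$. By Lemma~\ref{lem_chamber}(i), a pair of antipodes in $C$ splits off a line from $X$. Hence $C'$ contains no such pair.

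Let $\mu$ be the normalized center of mass of $C'$. It is an interior point of $C$ and is fixed by $\Theta$. We call $\iota\mu$ the \emph{center} of the chamber $\iota$, and put
\[M=E\mu,\qquad K=M\cap S .\]
The set $M$ is minimal and $u(M)=\{\mu\}$. Composing with $\rho$ shows that every point of $K$ is the center of a chamber in $S$. Define
\[f(\xi)=\min_{m\in M}|\xi,m|,\qquad R(\xi)=\sup_{m\in M}|\xi,m| .\]
Both functions are $G$-invariant, lower semicontinuous and $1$-Lipschitz. Since $\rho(M)=K$, and by \eqref{eq_pi} for the dual points $\pm s$, we have
\begin{equation}\label{eq_fR}
f(s)=\min_{q\in K}|s,q|,\qquad R(s)=\pi-f(-s)=\max_{q\in K}|s,q|\qquad(s\in S).
\end{equation}

\begin{lem}\label{lem_radius}
We have $R>\frac\pi2$ on $\tits X'$.
\end{lem}

\begin{proof}
Suppose that $B=\{\xi\in\tits X':R(\xi)\leq\frac\pi2\}$ is non-empty. It is $G$-invariant, and it is the ideal boundary of the intersection of the horoballs $\{b_m\leq0\}$, $m\in M$, in $X'$. Since $G$ fixes no point of $B$, the intrinsic radius of $B$ exceeds $\frac\pi2$ \cite[Proposition~1.4]{BL}.

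By \cite[Proposition~3.6]{CM1}, there are minimal closed convex sets with ideal boundary $B$, and their union is a closed convex product $Y\times Z$ with $\tits Y=B$. This union is $G$-invariant. It equals $X'$, since $X'$ is geodesically complete and cocompact.

Every point of $B$ has an antipode in $B$, so $M\subset\tits Z$. As $u$ respects the join $B\circ\tits Z$, the set $C'$ is the join of the non-empty sets $C'\cap B$ and $C'\cap\tits Z$. The first contains no antipodes, so no point of the second is interior to $C'$. But $\mu$ is such a point.
\end{proof}

\subsection{Isolated points}

\begin{prop}\label{prop_isolated}
There are $\eps>0$ and a dense $G_\delta$-subset $M_0\subset M$ such that $|m,m'|>\eps$ whenever $m\in M_0$ and $m'\in M\setminus\{m\}$.
\end{prop}

\begin{proof}
Choose $q_0\in K$ in as few singular spheres as possible. Then for small $\eps<\frac\pi4$, every singular sphere which meets the closed $\eps$-ball around $q_0$ contains all points of $K$ in this ball. For $m\in M$ put $\Pi(m)=\{m'\in M:|m,m'|\leq\eps\}$.

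We claim that $\Pi(q_0)\subset K$. Let $m\in\Pi(q_0)$, and let $s\in S$ be regular with $|s,q_0|\leq\eps$. The point $q=T_sm$ lies in $K\cap\Pi(q_0)$, and $T_s$ maps the segment $sm$ isometrically onto $sq$. All points of $sq$ other than $q$ are regular, since a singular sphere through one of them would contain $q$ and hence $s$. So $sm$ never leaves $S$, and $m=q$.

The compact-valued map $\Pi$ is upper semicontinuous in the cone topology. Hence it is continuous at the points of a dense $G_\delta$-set $M_0$ \cite{Fort}. Let $m\in M_0$. Composing $u$ with an element of $E$ that takes $\mu$ to $m$, we find $T\in E$ with $T(M)=\{m\}$. Choose $g_j\in G$ converging to $T$ on a countable dense subset of $K$. As $K$ is Tits-compact, lower semicontinuity of the Tits angle shows that $g_jK\to\{m\}$. Thus $g_jq_0\to m$ and $\Pi(g_jq_0)\to\{m\}$. By continuity, $\Pi(m)=\{m\}$.
\end{proof}

\section{Horizontal points}\label{sec_hor}

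\subsection{Horizontal flats}

Let $\cG$ be the space of lines $c$ with $c^+\in M$. It is compact modulo $G$. If $c\in\cG$ and $\ell=c^-$, then $R(\ell)=\pi$, and so $R(\xi)+|\xi,\ell|\geq\pi$ for all $\xi$.

\begin{dfn}
A point $\xi$ is \emph{horizontal} for $\ell$ if $R(\xi)+|\xi,\ell|=\pi$. For $0<r<\pi$, let $V_r(\ell)$ be the set of horizontal points at distance $r$ from $\ell$.
\end{dfn}

We record three properties.
\begin{itemize}
\item A horizontal point lies on a geodesic from $\ell$ to \emph{every} antipode of $\ell$ in $M$. In particular, $V_r(\ell)\subset\tits P(c)$ for every $c\in\cG$ with $c^-=\ell$.
\item If $c_j\to c$ in $\cG$, then limits of points of $V_r(c_j^-)$ lie in $V_r(c^-)$. This follows from semicontinuity.
\item In the ideal boundary of a flat containing $c$, the horizontal points form a convex set. Indeed, the homogeneous extension of $\cos R$ to the flat is concave and at most $\<\cdot,c^+\>$, and horizontal points are those where equality holds.
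\end{itemize}

A flat containing $c\in\cG$ is \emph{horizontal} if all points of its ideal boundary close to $c^-$ are horizontal. Let $d\geq1$ be the largest dimension of a horizontal flat.

Fix a small rational $r_0\in(0,\eps/2)$, with $\eps$ from Proposition~\ref{prop_isolated}. Let $\cZ\subset\cG$ be the set of lines $c$ lying in a $d$-flat whose ideal points within distance $r_0$ of $c^-$ are all horizontal. We choose $r_0$ so that $\cZ\neq\emptyset$. The set $\cZ$ is closed and invariant.

The next lemma produces flats from almost spherical configurations. It is a variant of Kleiner's construction of flats from Tits spheres \cite{Kle} which keeps track of $f$ and $R$.

\begin{lem}\label{lem_flat}
Let $\tau\subset S^d$ be a closed hemisphere and $a$ an interior point of $\tau$. Let $\psi_j:\tau\to\tits X$ be maps with $\lim_\om|\psi_js,\psi_js'|=|s,s'|$ for all $s,s'\in\tau$. Then there is an isometric embedding $\Phi:\R^{d+1}\to X$ whose boundary map satisfies
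\[f(\Phi s)\leq\lim\nolimits_\om f(\psi_js),\qquad R(\Phi s)\leq\lim\nolimits_\om R(\psi_js)\qquad(s\in\tau),\]
and $R(\Phi(-a))\leq\pi-\lim_\om f(\psi_ja)$.
\end{lem}

\begin{proof}
Put $\varphi=\lim_\om f(\psi_ja)$. Fix a finite set $Q\subset\tau$, a radius $N$ and a small $\delta>0$. Let $B\subset\R^{d+1}$ be the $\delta$-ball around $a$, and choose a finite $\delta^2$-net in $B$ containing $a$.

For $p$ in the net and $t>0$, send $tp$ to the point at distance $t|p|$ from $o$ on the ray to $\psi_j(p/|p|)$. For $\om$-almost every $j$, this map is $(1+\delta)$-Lipschitz. By the Kirszbraun theorem of Lang and Schroeder \cite{LS}, it extends to a $(1+\delta)$-Lipschitz map $\Psi:tB\to X$. For $\om$-almost every $j$ and all large $t$ we have, uniformly in $p\in B$,
\begin{align*}
t^{-1}b_{\psi_js}(\Psi(tp))&=-\<s,p\>+O(\delta^2)&&(s\in Q),\\
t^{-1}|o,\Psi(tp)|&=\<a,p\>+O(\delta^2),\\
t^{-1}b_m(\Psi(tp))&\geq-\cos\varphi-O(\delta)&&(m\in M).
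\end{align*}
The last estimate is uniform in $m$ because $M$ is compact and $t^{-1}b_m(\Psi(ta))$ is continuous in $m$ and increases to $-\cos|m,\psi_ja|$.

By the divergence theorem, the derivatives $-\D_s(b_{\psi_js}\circ\Psi)$, $s\in Q$, and $\D_a|o,\Psi|$ have mean value $1+O(\delta)$ over $tB$. They are bounded above by $1+\delta$. Hence, for large $t$, there is a ball of radius $N$ in $tB$ on which all their mean values are $1+O((|Q|+1)\delta)$. Let $x$ be the image of its center, and choose $g\in G$ moving $x$ into a fixed compact set.

Now let $Q$ increase to a dense subset of $\tau$ and let $N\to\infty$. At each stage take $\delta$ sufficiently small, and then $t$ sufficiently large. The recentered maps $g\Psi$ subconverge to a $1$-Lipschitz map $\Phi:\R^{d+1}\to X$. We may assume that $g\psi_js\to\xi_s$ for $s$ in the dense set, and that $go\to\xi\in\geo X$.

In the limit, $b_{\xi_s}\circ\Phi$ has derivative $-1$ in direction $s$. So $\Phi$ maps each line with direction $s$ isometrically onto a line to $\xi_s$. Since $\tau$ is a hemisphere, $\Phi$ is an isometric embedding, and $\Phi s=\xi_s$. In the same way $\Phi(-a)=\xi$. The first two inequalities follow from semicontinuity on the dense set, and then from Lipschitz continuity on all of $\tau$.

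By convexity and the third estimate, every $b_m$ has slope at least $-\cos\varphi-O(\delta)-O(N/t)$ on the last $N$ units of the segment $ox$. Since $M$ is invariant, every $b_m$ has slope at most $\cos\varphi$ along the limit ray to $\xi$. Thus $R(\xi)\leq\pi-\varphi$.
\end{proof}

For $c\in\cZ$, choose a $d$-flat as in the definition of $\cZ$. Let $W_c\subset V_{r_0}(c^-)$ be the set of its ideal points at distance $r_0$ from $c^-$. This is a $(d-2)$-sphere, and it is empty if $d=1$. Define $\theta_0$ by $\cos\theta_0=\cos^2r_0$. In a suspension with pole $\ell$, two points at distance $r_0$ from $\ell$ have distance $\theta_0$ precisely when their directions are perpendicular.

\begin{prop}\label{prop_noz}
Let $c\in\cZ$ and $\ell=c^-$. Suppose that $m_j\in M_0$ and $|\ell,m_j|\to\pi$. Then there are no $1$-Lipschitz paths $\si_j:[0,\pi]\to\tits X$ from $\ell$ to $m_j$ such that
\[\limsup_j|\si_j(r_0),\xi|\leq\theta_0\qquad\text{for all }\xi\in W_c .\]
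\end{prop}

\begin{proof}
Suppose that there are such paths. In the ultrapower of $\tits X$, the points $\ell$ and $m_\om=(m_j)$ are antipodes. The geodesics between them form a suspension, which contains $W_c$ and the ultralimit $\si_\om$ of the paths.

The directions of $W_c$ form a round sphere. The direction of $\si_\om$ is within $\frac\pi2$ of all of them, hence perpendicular to all of them. So $\ell$, $m_\om$, $W_c$ and $\si_\om$ span a round $d$-hemisphere $\tau$. The point $a=\si_\om(\pi-r_0)$ is interior to $\tau$. By Proposition~\ref{prop_isolated}, $f(\si_j(\pi-r_0))\to r_0$.

Lemma~\ref{lem_flat} gives a $(d+1)$-flat containing a line $c'\in\cZ$ from $\ell'=\Phi\ell$ to $\Phi m_\om\in M$. Both $W_{c'}:=\Phi(W_c)$ and $\xi'=\Phi(-a)$ lie in $V_{r_0}(\ell')$, and the direction of $\xi'$ is perpendicular to those of $W_{c'}$.

Now repeat the construction with $c'$. Choose $m'_j\in M_0$ converging to $c'^+$, so that $|\ell',m_j'|\to\pi$. Since $R(\xi')=\pi-r_0$, there are $1$-Lipschitz paths $\si'_j:[0,\pi]\to\tits X$ from $\ell'$ to $m'_j$ with $\si'_j(r_0)=\xi'$. We obtain a new $(d+1)$-flat. In it the image of $W_{c'}$, the image of $\xi'$, and the point in the direction opposite to $\xi'$ are all horizontal. By convexity, this flat is horizontal. This contradicts the choice of $d$.
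\end{proof}

\begin{cor}\label{cor_visible}
Let $c\in\cZ$ and $\ell=c^-$.
\begin{enumerate}
\item[(i)] There are $D>0$ and a non-empty open set $U\subset M$ such that each $m\in U$ is joined to $\ell$ by a line passing within distance $D$ of $c(0)$.
\item[(ii)] Let $c'$ be a line from $\ell$ to a point of $M_0$. Then a subset of $Y_{c'}$ is bounded if the Busemann functions of the directions of $W_c$ are uniformly bounded above on it.
\end{enumerate}
\end{cor}

\begin{proof}
(i) We claim that all points of $M_0$ near $c^+$ are joined to $\ell$ by lines. Otherwise, let $m_j\in M_0$ be counterexamples converging to $c^+$. Then $|\ell,m_j|=\pi-\delta_j$ with $\delta_j\to0$.

If $\delta_j=0$, let $\si_j$ be the geodesic from $\ell$ to $m_j$ through the point $z$ of Lemma~\ref{lem_invisible}. Then $|\si_j(r_0),\xi|\leq\theta_0$ for $\xi\in W_c$.

If $\delta_j>0$, let $\si_j$ be the segment $\ell m_j$, extended as a constant path. For $\xi\in W_c$ we have $|\xi,m_j|\leq\pi-r_0$. So the triangle $\triangle(\ell,\xi,m_j)$ has perimeter less than $2\pi$, and its comparison angle $\alpha$ at $\ell$ satisfies $\cos\alpha\geq-\cot r_0\tan(\delta_j/2)$. Hence $|\si_j(r_0),\xi|\leq\theta_0+o(1)$.

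This contradicts Proposition~\ref{prop_noz} and proves the claim. For each $D\in\N$, the points of $M$ joined to $\ell$ by a line within distance $D$ of $c(0)$ form a closed set. By Baire's theorem, one of these sets has non-empty interior.

(ii) An unbounded such set accumulates at a point of $\geo Y_{c'}$ within $\frac\pi2$ of all directions of $W_c$. The geodesic from $\ell$ to $c'^+$ in this direction contradicts Proposition~\ref{prop_noz}, applied to a constant sequence.
\end{proof}

\subsection{Packing numbers}

Let $c\in\cG$ and $\ell=c^-$. For $\xi\in V_r(\ell)$, let $\beta_\xi$ be the Busemann function on $X_\ell$ of the direction of $\xi$, normalized to vanish at the point $y_c\in Y_c$ given by $c$. Put
\[h=\max\big(\{0\}\cup\{\beta_\xi:\xi\in V_{r_0}(\ell)\}\big).\]

\begin{dfn}
Let $L\in\N$. Two points $\xi,\xi'\in V_r(\ell)$ are \emph{$L$-separated for $c$} if
\begin{equation}\label{eq_sep}
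\max\big\{h(y),\ |y,p|-L,\ \beta_\xi(p)+L,\ \beta_{\xi'}(p)+L\big\}\geq1
\end{equation}
for all $y,p\in Y_c$. Let $n_{r,L}(c)$ be the largest cardinality of a subset of $V_r(\ell)$ whose points are pairwise $L$-separated for $c$.
\end{dfn}

The definition is designed to be stable under projections. Let $c'\in\cG$ be any line with $c'^-=\ell$. By \eqref{eq_proj}, projecting $y$ and $p$ to $Y_{c'}$ increases none of the four terms. So it makes no difference whether \eqref{eq_sep} is tested on $Y_c$, on $X_\ell$ or on $Y_{c'}$.

No point is separated from itself. If $\xi,\xi'$ are $L$-separated, then the points at distance $L$ on the rays from $y_c$ in their directions are at least $1$ apart. By cocompactness, $n_{r,L}$ is therefore bounded by a constant $N_L\geq 1$. It is invariant under $G$ and under shifts of the parameter of $c$.

\begin{lem}\label{lem_usc}
Let $c_j\to c$ in $\cG$. If $\xi_j,\xi_j'\in V_r(c_j^-)$ are $L$-separated for $c_j$ and converge to $\xi,\xi'$, then $\xi,\xi'$ are $L$-separated for $c$. In particular, $n_{r,L}$ is upper semicontinuous.
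\end{lem}

\begin{proof}
Realize $Y_{c_j}$ as a subset of $X$ through $c_j(0)$. After passing to a subsequence, these sets converge to a closed convex set $Y\subset Y_c$, and $V_{r_0}(c_j^-)$ converges to a subset $V\subset V_{r_0}(c^-)$. The directions of $\xi$, $\xi'$ and $V$ lie in $\geo Y$.

Suppose that $y,p\in Y_c$ violate \eqref{eq_sep}. By \eqref{eq_proj}, so do their projections to $Y$, if $h$ is defined using only $V$. Nearby points of $Y_{c_j}$ then violate \eqref{eq_sep} for $c_j$ when $j$ is large.
\end{proof}

Enumerate the pairs $(r_i,L_i)$, $i\geq1$, with $r_i\in(0,\pi)$ rational and $L_i\in\N$. The function
\[\nu=\sum_i2^{-i}N_{L_i}^{-1}\,n_{r_i,L_i}\]
is upper semicontinuous and invariant. So it attains its maximum on $\cZ$. We call a line of $\cZ$ \emph{maximal} if it realizes this maximum. Limits of maximal lines are maximal.

\begin{lem}\label{lem_transplant}
Every line in $\cG$ is parallel to a maximal line.
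\end{lem}

\begin{proof}
Fix a maximal line $c_*$, put $\ell=c_*^-$, and take $U$ and $D$ from Corollary~\ref{cor_visible}. Let $m\in U$, and let $c'$ be a line from $\ell$ to $m$ within distance $D$ of $c_*(0)$. Let $c_m$ be the line parallel to $c'$ which corresponds to the projection of $y_{c_*}$ to $Y_{c'}$ in $X_\ell$. It passes within distance $2D$ of $c_*(0)$.

We claim that $c_m$ is maximal. The cross section of the horizontal $d$-flat through $c_*$ is a flat in $X_\ell$ whose ideal boundary lies in $\geo Y_{c'}$. So it projects onto a parallel flat, and $c_m\in\cZ$. By \eqref{eq_proj}, all $\beta_\xi$ are non-positive at $y_{c_m}$, so renormalizing at this point does not decrease them. Hence points which are $L$-separated for $c_*$ are $L$-separated for $c_m$. The claim follows.

Now let $c\in\cG$. Since $M$ is minimal, finitely many translates of $U$ cover it. By cocompactness, there are $g_j\in G$ such that $m_j=g_j^{-1}c^+\in U$ and $|g_jc_*(0),c(-j)|$ is bounded. The maximal lines $g_jc_{m_j}$ end in $c^+$ and pass at bounded distance from $c(-j)$. After reparametrization they subconverge to a line parallel to $c$.
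\end{proof}

We can now show that horizontal points are never gained along a line.

\begin{thm}\label{thm_hor}
Let $q\in K$ and let $c$ be a line with $c^+=q$. Then every point which is horizontal for $-q$ is the image under $T_q$ of a point which is horizontal for $c^-$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem_transplant}, we may assume that $c$ is maximal. The elements of $\La$ defining $T_q$ take shifts of $c$, in the limit, to a maximal line $c_\infty$ from $-q$ to $q$.

Fix a rational $r\in(0,\pi)$. The map $T_q$ embeds $V_r(c^-)$ as a compact subset $V$ of $V_r(-q)$. By Lemma~\ref{lem_usc}, it takes $L$-separated sets for $c$ to $L$-separated sets for $c_\infty$. Since $\nu(c)=\nu(c_\infty)$, it follows that $n_{r,L}(c)=n_{r,L}(c_\infty)$ for all such $r$ and all $L$. Thus $V$ contains an $L$-separated set for $c_\infty$ of the largest possible cardinality.

Let $\xi\in V_r(-q)$. For every $L$, there is then some $\xi_L\in V$ which is not $L$-separated from $\xi$. By Corollary~\ref{cor_visible}(i), there is a line $c'$ from $-q$ to a point of $M_0$. We can choose $y_L,p_L\in Y_{c'}$ violating \eqref{eq_sep} for $\xi,\xi_L$ and $c_\infty$. By Corollary~\ref{cor_visible}(ii), the sequence $(y_L)$ is bounded. Hence
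\[|y_{c'},p_L|\leq L+O(1),\qquad\beta_\xi(p_L)\leq-L+1,\qquad\beta_{\xi_L}(p_L)\leq-L+1 .\]
By comparison, the rays from $y_{c'}$ in the directions of $\xi$ and $\xi_L$ both pass within $O(\sqrt L)$ of $p_L$. So they are $O(\sqrt L)$ apart at time $L$, and $\xi_L\to\xi$. Therefore $\xi\in V$.

The general case follows by continuity. Indeed, the segment from $-q$ to a horizontal point consists of horizontal points, and $T_q$ is isometric on $\tits P(c)$.
\end{proof}

\section{The Tits boundary of a periodic Morse flat}\label{sec_final}

\subsection{Voronoi cells}

\begin{lem}\label{lem_normal}
Let $s\in S$ and let $q$ be a point of $K$ nearest to $s$. Then there is a chamber $\iota$ in $S$ with center $q$ such that $s\in\iota(A)$.
\end{lem}

\begin{proof}
We may assume $s\neq\pm q$. Suppose first that $s$ is regular, and let $\iota$ be any chamber in $S$ with center $q$. Let $\gamma$ be the half-circle from $q$ through $-s$ to $-q$. Its great circle contains $s$, so $\gamma$ meets $\Si$ in finitely many points. Choose $\zeta\neq\pm q$ on $\gamma$ such that all points of $q\zeta$ other than $q$ are regular.

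By \eqref{eq_fR}, the point $-s$ is horizontal for $-q$. Given $x\in X$, let $c$ be a line through $x$ to $q$. By Theorem~\ref{thm_hor}, $c$ bounds a flat half-plane $H$ with $T_q(\geo H)=\gamma$. By Lemma~\ref{lem_overlap}, $\geo H$ starts along $\gamma$. It cannot leave $S$ at a regular point, so it contains $\zeta$. Thus $\angle_x(q,\zeta)=|q,\zeta|$ for all $x$. Lemma~\ref{lem_chamber}(ii) gives $\zeta\in\iota(C)$, and hence $s\in\iota(A)$.

In general, replace $s$ by the midpoint of $qs$, so that $q$ is the only nearest point. Then approximate by regular points and use compactness of the family of chambers in $S$.
\end{proof}

\subsection{Chambers cover the sphere}

\begin{thm}\label{thm_cover}
Every point of $S$ lies in a chamber.
\end{thm}

\begin{proof}
The union of the chambers in $S$ is closed. If the theorem fails, then this union misses a regular point $s_0$. Take a nearest point of $K$ and a normalized chamber $\iota$ as in Lemma~\ref{lem_normal}. Replacing $u$ by $\iota u$, we may assume that $\iota$ is the inclusion of $C$. Thus $s_0$ lies in
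\[\Vor=\{s\in S\cap A: f(s)=|s,\mu|\}.\]
This set is convex. It contains $C$ because $u(M)=\{\mu\}$. Also $s_0\neq-\mu$, since otherwise $K=\{\mu\}$ and $R(\mu)=0$, contrary to Lemma~\ref{lem_radius}. The segment $\mu s_0$ therefore meets $\D C$ in an interior point of $\Vor$.

\medskip
\noindent\emph{Step 1: A wall through the Voronoi cell.}
Let $a$ be an interior point of $C$ and let $p\in\D C$. Suppose that the great circle through $a$ and $p$ is regular just beyond $p$. For $x\in X$ choose a line $c_x$ through $x$ to $a$. By Lemma~\ref{lem_chamber}(i), it bounds a flat half-plane $H_x$ with $p\in\geo H_x$. We claim:
\begin{equation}\label{eq_leave}
\text{for some $x$, the geodesic $\geo H_x$ leaves $S$ at $p$.}
\end{equation}
Otherwise all these geodesics contain a common point $\zeta\in S\setminus C$ slightly beyond $p$. This contradicts Lemma~\ref{lem_chamber}(ii).

In particular, $\D C\subset\Si$. Since $s_0$ is regular, $\Si\cap A$ is a finite union of proper subspheres of $S\cap A$. So we can choose $p\in\D C$ in the interior of $\Vor$ such that, near $p$, the set $\Si\cap A$ is a single hypersphere of $S\cap A$. Then $C$ agrees near $p$ with a hemisphere of $S\cap A$. Let $z\in S\cap A$ be the center of this hemisphere, and put
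\[\tau_\pm=\{s\in S:\pm\<s,z\>\geq0\},\qquad\si=\tau_+\cap\tau_- .\]
Then $C\subset\tau_+$, and $\mu$ lies in the interior of $\tau_+$. Moreover $S_0\subset\si$, so $z\in\tits X'$.

\medskip
\noindent\emph{Step 2: A third direction.}
Let $a=\cos\delta\,p+\sin\delta\,z$, where $\delta>0$ is so small that $a$ is interior to $C$ and $|a,\D C|=\delta$. Choose $x$ as in \eqref{eq_leave}. The elements of $\La$ defining $T_p$ take $H_x$, in the limit, to a flat plane in $P(p)$. Its ideal boundary consists of two half-circles from $p$ to $-p$. One of them passes through $a$ and $z$. Let $y$ be the midpoint of the other.

Then $|y,z|=\pi$. Lemma~\ref{lem_overlap}, applied to the sector of $H_x$ between $p$ and $c_x^-$, shows that $y\neq-z$. The point $\xi=T_pc_x^-$ lies on the half-circle through $y$, at distance $\pi-\delta$ from $p$. It is an antipode of $a$.

By \eqref{eq_dual}, $\xi$ is dual to $a$. All points of $E(\D C)$ have distance at least $\delta$ from $a$, since $u$ maps them into $\D C$. So \eqref{eq_pi} gives
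\begin{equation}\label{eq_far}
|\xi,\eta|\leq\pi-\delta\qquad\text{for all }\eta\in E(\D C).
\end{equation}

\medskip
\noindent\emph{Step 3: A third hemisphere.}
Let $v\in\si$ be perpendicular to $p$, and suppose that $v\in A$ or $v\perp A$. Put $p_t=\cos t\,p+\sin t\,v$. We claim that for small $t>0$,
\begin{equation}\label{eq_tangent}
|p_t,E(\D C)|=O(t^2).
\end{equation}
If $v\in A$, then $p_t\in\D C$. So let $v\perp A$. Let $q_t\in K$ be nearest to $p_t$. By Lemma~\ref{lem_normal}, $p_t=\iota_ta_t$ for a normalized chamber $\iota_t$ in $S$ with center $q_t$ and some $a_t\in S\cap A$.

Since $p$ is interior to $\Vor$, we can write $p=\alpha\mu+\alpha'p'$ with $p'\in\Vor$ and $\alpha,\alpha'>0$. We have $\<q_t-\mu,p'\>\leq0$ and $\<q_t-\mu,p_t\>\geq0$. Hence
\[\tfrac\alpha2\|q_t-\mu\|^2\leq\<q_t-\mu,p_t-p\>,\qquad\text{and so}\qquad\|q_t-\mu\|=O(t).\]

Let $B_t:A\to A$ be $\iota_t$ followed by the orthogonal projection to $A$. Because $u$ is $1$-Lipschitz and $u\iota_t=\id$, the bilinear form $\<(\id-B_t)\,\cdot,\cdot\>$ is non-negative on $C\times C$. Its value at $(\mu,\mu)$ is $1-\<q_t,\mu\>=O(t^2)$. As $\mu$ is an interior point, $\|\id-B_t\|=O(t^2)$. From $B_ta_t=\cos t\,p$ we get $\|a_t-p\|=O(t^2)$. Thus $|p_t,\iota_tp|=O(t^2)$, which proves \eqref{eq_tangent}.

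In the suspension $\tits P(p)$ we have
\[\cos|\xi,p_t|=-\cos\delta\cos t+\sin\delta\sin t\cos|y,v| .\]
By \eqref{eq_far} and \eqref{eq_tangent}, the left hand side is at least $-\cos\delta-O(t^2)$. So $|y,v|\leq\frac\pi2$. The convex hull of $\pm p$ and all admissible $v$ is $\si$. Therefore $y$ is within $\frac\pi2$ of all points of $\si$, and hence at distance exactly $\frac\pi2$ from them. So $y$ is the center of a round hemisphere $\tau'$ with boundary $\si$.

Since $|y,z|=\pi$, the union $\tau_+\cup\tau'$ is a round sphere. The hemisphere $\tau_-\neq\tau'$ contains regular points, so it is not a side of a non-trivial lune. Thus $\tau_-\cup\tau'$ is a round sphere as well. For the same reason it does not bound a round hemisphere, and so it bounds a flat $F'$.

\medskip
\noindent\emph{Step 4: All of $K$ lies on one side.}
First, no chamber in $S$ meets the interiors of both $\tau_+$ and $\tau_-$. Indeed, let $T$ pull from $y$. It is isometric on the chamber, preserves distances from $y$, and takes values in a suspension with pole $Ty$. So $\cos|y,\cdot|$ is a sinusoid along each segment in the chamber. But $\cos|y,s|=-|\<s,z\>|$ for $s\in S$, and this has a corner on $\si$.

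Consequently, a chamber in $S$ with center on $\si$ lies in $\si$. Let $s$ be an interior point of $\tau_+$. Lemma~\ref{lem_normal}, applied to $-s$, shows that no point of $K$ farthest from $s$ lies on $\si$.

Suppose that some point $q\in K$ farthest from $s$ lies in the interior of $\tau_-$. Let $s'\in\tau'$ correspond to $s$ under the isometry $\tau_+\to\tau'$ fixing $\si$, and let $c\subset F'$ be a line to $q$. The map $T_q$ is isometric on $\tits P(c)\supset\tau_-\cup\tau'$ and fixes $\tau_-$, so $T_qs'=s$. By \eqref{eq_fR}, the point $s$ is horizontal for $-q$. Theorem~\ref{thm_hor} and the injectivity of $T_q$ on $\tits P(c)$ show that $s'$ is horizontal for $c^-$. Hence
\[R(s')=|s',q|=|s,q|=R(s).\]
If $q'\in K$ lies in the interior of $\tau_+$, then in the sphere $\tau_+\cup\tau'$ we see that $|s,q'|<|s',q'|\leq R(s)$. So $q'$ is not farthest from $s$.

Thus the points of $K$ farthest from $s$ lie either all in the interior of $\tau_+$ or all in the interior of $\tau_-$. Each alternative holds on a closed subset of the interior of $\tau_+$, which is connected. The first one occurs: for small $t>0$ the point $\cos t\,p-\sin t\,z$ lies in $\Vor$, so its antipode is an interior point of $\tau_+$ from which $\mu$ is farthest. Hence the first alternative always holds.

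A point $q\in K$ is farthest from $-q$, so it cannot lie in the interior of $\tau_-$. Therefore $K\subset\tau_+$, and $R(z)\leq\frac\pi2$ by \eqref{eq_fR}. This contradicts Lemma~\ref{lem_radius}.
\end{proof}

\subsection{Duality and rigidity}

\begin{proof}[Proof of Theorem~\ref{thm_A}]
Let $\xi\in\geo X$. Choose a point $\eta$ dual to $\xi$ and an antipode $s\in S$ of $\eta$. By \eqref{eq_pi}, $\xi\in Es$. By Theorem~\ref{thm_cover}, $s$ lies in a chamber, so $Es$ is minimal. Hence every orbit closure is minimal. By \eqref{eq_dual}, the endpoints of every line are dual.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Theorem~\ref{thm_A}, the group $\Isom(X)$ satisfies the duality condition. By Theorem~\ref{thm_reg}, $\tits X$ has a non-empty relatively compact open subset. So Theorem~\ref{thm_st4} applies.

If $X$ is neither a product nor a symmetric space or building of rank at least $2$, then $X$ has a rank one isometry. The endpoints of its axis are isolated in $\tits X$, so the Tits metric has infinite diameter. A group with full limit set contains a rank one isometry once this diameter exceeds $2\pi$ \cite{BaBu}. In particular $\Ga$ does.
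\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_B}]
By Theorem~\ref{thm_A} with $G=\Ga$, a group of finite Morse rank satisfies the duality condition. Under these two hypotheses, the decomposition is \cite[Theorem~D]{St4}.

If $\Z^n\leq\Ga$, then the Flat Torus Theorem gives a $\Ga$-periodic $n$-flat. If it bounded a flat half-space, then cocompactness would give an $(n+1)$-flat. So it is Morse.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_C}]
One implication is the Main Theorem. Conversely, the axis of a rank one isometry is a periodic Morse flat. A symmetric space or Euclidean building with a geometric group action has periodic flats of maximal dimension \cite[Lemma~8.3]{Mos}, \cite[Theorem~8.9]{BB95}, and these are Morse.
\end{proof}

\end{document}
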